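\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mc}{\mathcal}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The smallest singular value of symmetric random matrices with finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A_n$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent copies of a random variable $\xi$ with mean $0$ and variance $1$. With no further assumption on $\xi$, we prove that
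\[\P[s_n(A_n)\le\epsilon/\sqrt n]\le(2/\pi+o(1))\epsilon+2e^{-cn}\quad\text{for all }\epsilon\ge0,\]
and that the constant $2/\pi$ is sharp. With a larger constant, the bound holds for entries that are neither centered nor identically distributed. The best previous estimate, due to Campos, Jenssen, Michelen, and Sahasrabudhe, has an unspecified constant and requires i.i.d.\ sub-Gaussian entries.

The main new ingredients are a bound on the density of the solution of a random symmetric linear system at exponentially small scales, and a non-stationary phase estimate for quadratic forms in random signs.
\end{abstract}
\maketitle

\section{Introduction}

Write $s_1(M)\ge\dots\ge s_n(M)$ for the singular values of an $n\times n$ matrix $M$. If $M_n$ has i.i.d.\ sub-Gaussian entries with mean $0$ and variance $1$, then by a theorem of Rudelson and Vershynin \cite{RV08},
\begin{equation}\label{eq:RV}
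\P[s_n(M_n)\le\epsilon/\sqrt n]\le C\epsilon+2e^{-cn}\quad\text{for all }\epsilon\ge0.
\end{equation}
This has been refined in two directions. Rebrova and Tikhomirov \cite{RT} removed the sub-Gaussian hypothesis, and Livshyts, Tikhomirov, and Vershynin \cite{LTV} allowed independent, uniformly anticoncentrated entries with $\E\|M_n\|_{\HS}^2=O(n^2)$. In the other direction, Sah, Sahasrabudhe, and Sawhney \cite{SSS} showed that $C=1+o(1)$ is admissible in \eqref{eq:RV}. For random signs, see also the recent work of He and Cheng \cite{HC} and Gong \cite{Gong}.

Progress has been slower for symmetric matrices $A_n$ with i.i.d.\ entries on and above the diagonal. Costello, Tao, and Vu \cite{CTV} proved that a symmetric sign matrix is invertible with high probability, and stronger bounds followed in \cite{Ngu,Ver,FJ,CMMM}. For sub-Gaussian entries, Jain, Sah, and Sawhney \cite{JSS}, improving on Vershynin \cite{Ver}, obtained
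\[\P[s_n(A_n)\le\epsilon/\sqrt n]\le C\epsilon^{1/8}+2e^{-c\sqrt n}.\]
Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS1,CJMS2} then proved the full analogue of \eqref{eq:RV}, again for i.i.d.\ sub-Gaussian entries. Song and Wang \cite{SW} extended some of their methods to inhomogeneous sub-Gaussian matrices. More is known when $\epsilon=0$. Liang, Yu, and Yu \cite{LYY} proved an exponential singularity bound with no moment assumption, and a preprint of OpenAI \cite{OAI} determines the rate $(1/2+o(1))^n$ for signs.

We carry out both refinements of \eqref{eq:RV} for symmetric matrices. Let $K\ge2$. Call a random variable $a$ \emph{$K$-nondegenerate} if
\[\P[1/K\le|a-a'|\le K]\ge1/K,\]
where $a'$ is an independent copy of $a$. Let $\mc A_n(K)$ be the class of real symmetric $n\times n$ random matrices $A$ whose entries on and above the diagonal are independent, whose off-diagonal entries are $K$-nondegenerate, and which satisfy $\E\|A\|_{\HS}^2\le Kn^2$.

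\begin{theorem}\label{thm:main}
There are $C,c>0$, depending only on $K$, such that for all $A\in\mc A_n(K)$ and $\epsilon\ge0$,
\[\P[s_n(A)\le\epsilon/\sqrt n]\le C\epsilon+2e^{-cn}.\]
\end{theorem}

For identically distributed entries we find the optimal constant.

\begin{theorem}\label{thm:sharp}
Let $\xi$ have mean $0$ and variance $1$, and let $A_n$ be symmetric, with independent copies of $\xi$ on and above the diagonal. There are $C,c>0$ and a sequence $\delta_n\to0$, depending only on the law of $\xi$, such that for all $\epsilon\ge0$,
\[\Big(\frac2\pi-\delta_n\Big)\epsilon-C\epsilon^{3/2}-2e^{-cn}\le\P[s_n(A_n)\le\epsilon/\sqrt n]\le\Big(\frac2\pi+\delta_n\Big)\epsilon+2e^{-cn}.\]
In particular, the probability is $(2/\pi+o(1))\epsilon$ whenever $e^{-cn/2}\le\epsilon=o(1)$.
\end{theorem}

\begin{remark}
(1) Theorem~\ref{thm:main} covers i.i.d.\ entries with any nonconstant law of finite variance, adjacency matrices of $G(n,p)$ for fixed $p\in(0,1)$, and deterministic symmetric shifts of these with Hilbert--Schmidt norm $O(n)$. The constant in Theorem~\ref{thm:sharp} appears to be new even for random signs.

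(2) Some bound on the size of $A$ is necessary. Take random signs off the diagonal, $A_{11}=0$, and $A_{ii}=n^3$ for $i>1$. Then the Schur complement formula gives $s_n(A)=O(n^{-2})$ deterministically.

(3) We do not determine the optimal $c$. For signs one expects that $2e^{-cn}$ can be replaced by $(1/2+o(1))^n$, and we do not prove this. At $\epsilon=0$ our theorems add nothing to \cite{LYY,OAI}.
\end{remark}

The proof has three parts. In Section~\ref{sec:density} we show that the direction of $B^{-1}u$ has density at most $L^n$ down to scale $e^{-cn}$. Inversion of randomness, due to Tikhomirov \cite{Tik}, is the starting point. Its second moment form, the passage to a lazy off-diagonal block, and the use of a negative correlation inequality all come from \cite{CJMS1,CJMS2}. Our stopping time argument is applied to the law of the solution itself, and so needs no bound of order $\sqrt n$ on $\|B\|$. In Section~\ref{sec:quadratic} we bound a weighted characteristic function of $\ip{B^{-1}X,X}$, using decoupling (cf.\ \cite{CTV,CJMS2}) and a discrete non-stationary phase argument. In Section~\ref{sec:main} we add exponentially small noise to the diagonal and use Wegner's spectral averaging \cite{Weg} to bound the density of eigenvalues. As in \cite{CJMS2}, the estimate is closed by bootstrapping.

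Theorem~\ref{thm:sharp} follows by combining these bounds with universality at energy $0$. Maltsev and Schlein \cite{MS} used a similar scheme for Hermitian matrices with smooth entries. Aggarwal \cite{Agg} proved the required universality when $\xi$ has a moment of order greater than $2$. In Appendix~\ref{app} we derive what we need for finite variance from a theorem of Landon, Sosoe, and Yau \cite{LSY}.

\subsection{Notation}
We write $|x|$ for the Euclidean norm, $\|M\|$ for the operator norm, and $P_V$ for the orthogonal projection onto $V$. The constants $C,c>0$ may change from line to line. They, and the constants implicit in $\lesssim$ and $O(\cdot)$, depend only on $K$ (or on the law of $\xi$) unless we say otherwise. We assume that $n$ is large, since for bounded $n$ both theorems hold after decreasing $c$.

\section{Preliminaries}

Let $a$ be $K$-nondegenerate, let $p=1/(2K)$, and let $b$ have the law of $|a-a'|$ conditioned to lie in $[1/K,K]$. The \emph{lazy version} of $a$ is the variable $h$ which equals $0$ with probability $1-p$, and $\pm b$ with a uniform sign otherwise. Such comparisons go back to \cite{KKS}. Put $\|s\|_a^2=\E\sin^2(bs/2)$. Since $|\E e^{isa}|^2=\E\cos(s(a-a'))\le1-4p\|s\|_a^2$, we have
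\begin{equation}\label{eq:lazy}
|\E e^{isa}|\le\E e^{ish}=1-2p\|s\|_a^2\le\exp(-2p\|s\|_a^2).
\end{equation}
For a vector $X$ with independent $K$-nondegenerate coordinates, define the lazy version coordinatewise and put $\|\zeta\|_X^2=\sum_i\|\zeta_i\|_{X_i}^2$. Then $\|\cdot\|_X$ satisfies the triangle inequality, and
\begin{equation}\label{eq:norm}
\|\zeta\|_X\le K|\zeta|/2,\qquad\|\zeta\|_X\ge|\zeta|/(4K)\quad\text{if }\|\zeta\|_\infty\le1/K.
\end{equation}

\begin{lemma}\label{lem:sb}
Let $X$ be as above, with lazy version $h$. For every matrix $R$ with $\|R\|\le1$ and every vector $u$,
\[\E e^{-|RX-u|^2/2}\le\E e^{-|Rh|^2/2}\le3\exp(-c\|R\|_{\HS}^2).\]
\end{lemma}
\begin{proof}
For the first inequality, write $e^{-|y|^2/2}=\E e^{i\ip{g,y}}$ with $g$ standard Gaussian, and use \eqref{eq:lazy}. The coordinates of $h$ are centered and bounded by $K$, and $\E|Rh|^2\ge pK^{-2}\|R\|_{\HS}^2$. The Hanson--Wright inequality \cite{RV13} therefore shows that $|Rh|^2\ge\frac12\E|Rh|^2$ except with probability $2\exp(-c\|R\|_{\HS}^2)$.
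\end{proof}

The next lemma replaces the usual bound on the operator norm. It is a volumetric form of the regularization arguments in \cite{RT,Liv}.

\begin{lemma}\label{lem:vol}
Let $B\in\mc A_n(K)$ and $R\ge1$. There is an event $\mc E_R$ of probability at least $1-2e^{-Kn/R}$ on which $\|B\|\le\sqrt{Rn}\,e^{2Kn/R}$ and
\[\Omega_R:=\{z\in[-1,1]^n:|Bz|\le\sqrt R\,n\}\quad\text{has volume at least }2^{n-1}e^{-2Kn/R}.\]
On $\mc E_1$, at least $n/2$ singular values of $B$ are at most $e^{4K}\sqrt n$.
\end{lemma}
\begin{proof}
The variables $U_j=\sum_{i\le j}B_{ij}^2$ are independent, so $\E\prod_j(1+U_j/(Rn))\le e^{Kn/R}$. The same holds for the sums over $i>j$. By Markov's inequality, the event
\[\mc E_R=\Big\{\prod_j\big(1+|Be_j|^2/(Rn)\big)\le e^{4Kn/R}\Big\}\]
has the stated probability. On this event Hadamard's inequality gives $\det(\mathrm{Id}+B^2/(Rn))\le e^{4Kn/R}$, which implies both claims about singular values. Let $z$ be uniform on $\prod_j[-r_j,r_j]$, where $r_j=(1+|Be_j|^2/(Rn))^{-1/2}$. Then $\E_z|Bz|^2\le Rn^2/3$, so $\Omega_R$ contains at least half of this box.
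\end{proof}

Call a nonzero $x\in\R^n$ \emph{compressible} if $\|x\|_1\le\gamma\sqrt n|x|$, where $\gamma$ is the constant of the following lemma (cf.\ \cite{RV08,Ver}).

\begin{lemma}\label{lem:comp}
There are $\gamma,c\in(0,1)$ such that for all $B\in\mc A_n(K)$ and $u\in\R^n$,
\[\P[Bv\in\R u\text{ for some compressible }v]\le e^{-cn}.\]
\end{lemma}
\begin{proof}
Fix $x$ with $|x|\ge\sqrt n/2$, and choose $I$ with $|I|\le\lceil n/2\rceil$ and $|x_I|^2\ge n/8$. Given the other entries, $(Bx)_{I^c}/|x_I|$ is an affine image of the block $B_{I^c\times I}$, whose linear part has $|I^c|$ orthonormal rows. By Lemma~\ref{lem:sb} there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq:single}
\P[|Bx-u'|\le c_0n]\le e^{-c_0n}\quad\text{for every }u'.
\end{equation}
Put $R=16K/c_0$, $r=c_0/(2\sqrt R)$, $\delta=c_0/4$, and $\gamma=r\delta^2$.

Suppose that $\mc E_R$ holds, and that $Bv\in\R u$ with $v$ compressible and $|v|=\sqrt n$. Then $Bv$ is within $c_0n/2$ of a point $u'$ of a deterministic set $\mc U\subseteq\R u$ of size $O(e^{2Kn/R})$. Every $x\in v+r\Omega_R$ satisfies $|Bx-u'|\le c_0n$ and lies in
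\[T=\Big\{x:|x|\ge\sqrt n/2,\ \sum_j(|x_j|-r)_+\le\gamma n\Big\}.\]
Moreover,
\[\vol T\le e^{\gamma n/(r\delta)}\int\exp\Big(-\sum_j\frac{(|x_j|-r)_+}{r\delta}\Big)dx\le(2r)^ne^{2\delta n}.\]
Integrate \eqref{eq:single} over $x\in T$, sum over $\mc U$, and divide by the lower bound for $\vol(r\Omega_R)$. The probability in question is at most $2e^{-Kn/R}+O(e^{4Kn/R+2\delta n-c_0n})$, and the last exponent equals $-c_0n/4$.
\end{proof}

Put $d=\lfloor\gamma^2n/8\rfloor$. If $v$ is incompressible and $|v|=\sqrt n$, then
\begin{equation}\label{eq:spread}
\gamma/4\le|v_i|\le4/\gamma\quad\text{for at least $d$ indices }i,
\end{equation}
since the smaller and the larger coordinates each contribute at most $\gamma n/4$ to $\|v\|_1$.

\section{Density of the solution vector}\label{sec:density}

Throughout this section $B\in\mc A_n(K)$ is almost surely invertible. Our aim is the following.

\begin{theorem}\label{thm:density}
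There are $L,c>0$ with the following property. Fix $u\ne0$ and let $v=\sqrt n\,B^{-1}u/|B^{-1}u|$. For every Borel set $S\subseteq\R^n$,
\[\P[v\in S]\le e^{-cn}+L^n\vol\big(S+[-e^{-cn},e^{-cn}]^n\big).\]
\end{theorem}

\subsection{A second moment estimate}
Fix $\alpha\in(0,1)$ and a set $I\subseteq[n]$ of size $d$. Let $1\le N\le\exp(c'\alpha^2n)$, where $c'=c'(K)$ is sufficiently small and $n$ is large in terms of $\alpha$. \emph{The constants in this subsection do not depend on $\alpha$.}

For $j\notin I$, let $h_j\in\R^I$ be independent lazy versions of the vectors $(B_{ij})_{i\in I}$. Let $\phi_j\ge0$ be the characteristic function of $h_j$, and let $\|\cdot\|_j$ be the corresponding quantity from \eqref{eq:norm}. Put $c_1=\gamma/(5K)$. We call $x\in\R^I$
\begin{itemize}
\item \emph{spread} if $\gamma N/8\le|x_i|\le5N/\gamma$ for all $i\in I$;
\item \emph{resonant} if $\|tx\|_j\le\alpha\sqrt n$ for some $j\notin I$ and some $t\in[c_1/N,\alpha]$.
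\end{itemize}
Fix a spread, nonresonant $x$, and put $\omega(h)=\exp(-\ip{h,x}^2/(2n))$. We first give a short proof of a negative correlation inequality of the type introduced in \cite{CJMS1}.

\begin{lemma}\label{lem:neg}
For every $j\notin I$ and every subspace $V\subseteq\R^I$ of dimension $k\ge0$,
\[\E\big[\omega(h_j)e^{-|P_Vh_j|^2/2}\big]\le Ce^{-c_2k}/N,\]
where $c_2=c_2(K)\in(0,1)$.
\end{lemma}
\begin{proof}
Let $t\sim\mc N(0,1/n)$, and let $g$ be an independent standard Gaussian vector in $V$. The left side equals $\E\phi_j(tx+g)$. By \eqref{eq:norm} and nonresonance,
\begin{equation}\label{eq:lcd}
\|tx\|_j^2\ge\min(ct^2N^2n,\alpha^2n)\quad\text{for }|t|\le\alpha.
\end{equation}
Since the density of $t$ is at most $\sqrt n$, it follows that for $y\ge0$,
\begin{equation}\label{eq:tail}
\P[|t|>\alpha]+\E\Big[e^{-p\|tx\|_j^2/2};\ \frac y{N\sqrt n}\le|t|\le\alpha\Big]\le\frac{Ce^{-cy^2}}N+3e^{-c\alpha^2n}.
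\end{equation}
Taking $y=0$ proves the case $k=0$. Consequently, for every $\zeta\in\R^I$,
\begin{equation}\label{eq:m}
0\le m_j(\zeta):=\E_t\phi_j(\zeta+tx)=\E[e^{i\ip{h_j,\zeta}}\omega(h_j)]\le\E\omega(h_j)\le C/N.
\end{equation}

If $k\ge\alpha^2n/(4K^2)$, then Lemma~\ref{lem:sb} gives the bound $3e^{-ck}\le3e^{-ck/2}/N$. Otherwise put $y=C_1\sqrt k$ with $C_1$ large, and split $\E\phi_j(tx+g)$ into three parts.

The part where $|g|>2\sqrt k$ is at most $Ce^{-k/2}/N$, by \eqref{eq:m}.

The part where $|t|\le y/(N\sqrt n)$ is $O(\sqrt k\,e^{-ck}/N)$. Indeed, this event has probability $O(\sqrt k/N)$, and for each $t$ we have $\E_g\phi_j(tx+g)\le\E e^{-|P_Vh_j|^2/2}\le3e^{-ck}$.

In the remaining part, if $|t|\le\alpha$ then $\|tx\|_j\ge2K\sqrt k\ge2\|g\|_j$ by \eqref{eq:lcd} and \eqref{eq:norm}. Hence $\phi_j(tx+g)\le e^{-p\|tx\|_j^2/2}$. By \eqref{eq:tail} and the upper bounds on $k$ and $N$, this part is $O(e^{-ck}/N)$.
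\end{proof}

For $y\in\R^{I^c}$ and $\theta\sim\mc N(0,\mathrm{Id}/n)$ in $\R^n$, define
\[F_I(x,y)=\E_\theta\prod_{j\notin I}\phi_j(y_j\theta_I+\theta_jx).\]
In $\ip{\theta,Bz}$, the entry $B_{ij}$ with $i<j$ has coefficient $\theta_iz_j+\theta_jz_i$. So \eqref{eq:lazy} gives, for all $z,u'\in\R^n$,
\begin{equation}\label{eq:F}
\E\exp\big(-|Bz-u'|^2/(2n)\big)\le F_I(z_I,z_{I^c}).
\end{equation}

\begin{lemma}\label{lem:second}
If $x$ is spread and nonresonant, then $\int_{|y|\le2N\sqrt n}F_I(x,y)^2\,dy\le C^nN^{-n-d}$.
\end{lemma}
\begin{proof}
Split $I^c$ into nearly equal parts $J_1,J_2$, so that $|J_\ell|-d\ge n/4$. We have $F_I(x,y)=\E_\theta\prod_jm_j(y_j\theta_I)$. By Cauchy--Schwarz and \eqref{eq:m},
\[F_I(x,y)^2\le(C/N)^{n-d}\,G_1(y)G_2(y),\qquad G_\ell(y)=\E_\theta\prod_{j\in J_\ell}m_j(y_j\theta_I).\]
On the ball $|y|\le2N\sqrt n$, Lebesgue measure is at most $(CN)^{n-d}$ times the law $\mc N(0,N^2\mathrm{Id})$. Under this law $G_1$ and $G_2$ are independent. It therefore suffices to show that $\E_yG_\ell\le C^nN^{-d-|J_\ell|}$.

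Let $H$ have rows $h_j$, $j\in J_\ell$. Computing the Gaussian integrals in $y$ and then in $\theta$ gives
\begin{equation}\label{eq:det}
\E_yG_\ell=\E\Big[\det(\mathrm{Id}+N^2H^{T}H/n)^{-1/2}\prod_{j\in J_\ell}\omega(h_j)\Big].
\end{equation}
Expose the rows in order, starting with $V=\R^I$. If $|P_Vh_j|^2>c_2\dim V$, \emph{select} $h_j$ and replace $V$ by $V\cap h_j^\perp$. Suppose that $\dim V=k$ at the end. The $d-k$ selected rows have Gram determinant at least $\prod_{l=k+1}^dc_2l\ge(c_2d/e)^{d-k}$. Hence the first factor in \eqref{eq:det} is at most $C^nN^{-(d-k)}$.

Now fix the set of selected indices, in one of at most $2^n$ ways. By Lemma~\ref{lem:neg}, given the earlier rows,
\[\E\omega(h_j)\le C/N,\qquad\E[\omega(h_j);\ h_j\text{ is not selected}]\le Ce^{-c_2k/2}/N,\]
since the current dimension is at least $k$. At least $n/4$ rows are not selected. Thus \eqref{eq:det} is at most
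\[C^nN^{-d-|J_\ell|}\sum_{k=0}^d\big(Ne^{-c_2n/8}\big)^k,\]
and the sum is at most $d+1$.
\end{proof}

\subsection{Heavy cubes}
\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\mu(S)=\P[\mc E_1,\ v\in S,\ v\text{ is incompressible}]$. By Lemmas~\ref{lem:vol} and~\ref{lem:comp}, it suffices to bound $\mu(S)$. Let $L\ge16/\gamma$ be a constant to be chosen, put $\alpha=L^{-40/\gamma^2}$, and let $N_*$ be the largest power of $2$ not exceeding $\exp(c'\alpha^2n)$. Call a dyadic cube of side $1/N$, where $1\le N\le N_*$, \emph{heavy} if its $\mu$-measure exceeds $(L/N)^n$. This forces $N>L$. We claim that
\begin{equation}\label{eq:count}
\text{there are at most }(C_0N/L^2)^n\text{ heavy cubes of side }1/N,
\end{equation}
where $C_0$ does not depend on $L$.

Assume \eqref{eq:count}. A maximal heavy cube of side $1/N$ has measure at most $(2L/N)^n$, because its parent is not heavy. So the union of all heavy cubes has measure at most $n(2C_0/L)^n$, which is exponentially small once $L\ge4C_0$. Every other cube of side $1/N_*$ has measure at most $L^n$ times its volume. Summing over those which meet $S$ proves the theorem.

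To prove \eqref{eq:count}, dilate by $N$, so that the heavy cubes become unit cubes $\Delta$. Put $\Delta^+=\Delta+[-1,1]^n$. Each $\Delta$ contains an incompressible point of norm $N\sqrt n$. By \eqref{eq:spread}, there is a set $I$ of size $d$ such that every $z\in\Delta^+$ has $z_I$ spread and $|z|\le2N\sqrt n$. At the cost of a factor $2^n$, we count the cubes with a fixed $I$.

\textbf{Case 1: $z_I$ is resonant for some $z\in\Delta^+$.} Fix an $(\alpha/N)$-net of $[c_1/N,\alpha]$ with at most $N+1$ points. By \eqref{eq:norm}, there are $j\notin I$ and a net point $t$ such that $\|tz'_I\|_j\le C\alpha\sqrt n$ for all $z'\in\Delta$. For such $z'$, at least $d/2$ indices $i\in I$ satisfy $\|tz_i'\|_{B_{ij}}\le C\alpha$.

For each $b\ge1/K$, the proportion of $s\in[-5N/\gamma,5N/\gamma]$ with $|\sin(bts/2)|\le2C\alpha$ is $O(\alpha)$, since $tN\ge c_1$. By Markov's inequality and Fubini's theorem, the proportion with $\|ts\|_{B_{ij}}\le C\alpha$ is also $O(\alpha)$. The cubes in this case therefore have total volume at most
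\[n(N+1)2^d(C\alpha)^{d/2}(CN)^n\le(C'N/L^2)^n.\]

\textbf{Case 2: $z_I$ is nonresonant for all $z\in\Delta^+$.} On $\mc E_1$, the vector $NBv\in\R u$ is within $n$ of a point $u'$ of a deterministic set $\mc U$ of size at most $C^n$. If also $Nv\in\Delta$, then $Nv+\Omega_1\subseteq\Delta^+$, and $|Bz-u'|\le2n$ on this set. Hence
\[\one[\mc E_1,\ Nv\in\Delta]\le C^n\sum_{u'\in\mc U}\int_{\Delta^+}e^{-|Bz-u'|^2/(2n)}\,dz.\]
Taking expectations and using \eqref{eq:F} gives $(L/N)^n\le C^n\int_{\Delta^+}F_I$. By Cauchy--Schwarz, $\int_{\Delta^+}F_I^2\ge(cL/N)^{2n}$. The sets $\Delta^+$ cover almost every point at most $3^n$ times, so by Lemma~\ref{lem:second} these integrals sum to at most $(C/N)^n$. There are thus at most $(CN/L^2)^n$ cubes in this case.
\end{proof}

\subsection{Arithmetic structure}
\begin{corollary}\label{cor:arith}
For each $\beta\in(0,1)$ there are $\alpha,c\in(0,1)$, depending on $K$ and $\beta$, such that the following holds. Fix $u\in\R^n$, a set $J$ with $|J|\ge\beta n$, and numbers $b_j\in[1/(2K),K]$. With probability at least $1-e^{-cn}$,
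\begin{equation}\label{eq:arith}
\sum_{j\in J}\sin^2\big(tb_j(B^{-1}u)_j\big)\ge\alpha\min(t^2|B^{-1}u|^2,n)\quad\text{whenever }|t|\,|B^{-1}u|\le e^{cn}.
\end{equation}
\end{corollary}
\begin{proof}
Assume $u\ne0$, and let $v,L,c$ be as in Theorem~\ref{thm:density}. Put $r=2/\sqrt\beta$ and $s_0=1/(Kr)$, and let $\delta>0$ be small. Let $S$ be the set of $x$ with $|x|=\sqrt n$ such that, for some $s\in[s_0,e^{cn/2}]$, at least $\beta n/4$ indices $j\in J$ satisfy $|x_j|\le r$ and $|\sin(sb_jx_j)|\le\delta$.

Points of $S+[-e^{-cn},e^{-cn}]^n$ have the same property with $r+1$ and $C\delta$ in place of $r$ and $\delta$, and with $s$ in a fixed $\delta$-net. Each such coordinate is confined to a set of measure $O(\delta)$, and the remaining coordinates lie in a ball of radius $2\sqrt n$. The volume is therefore at most $\delta^{-1}C^n(C\delta)^{\beta n/4}$, where $C=C(K,\beta)$. For small $\delta$, Theorem~\ref{thm:density} gives $\P[v\in S]\le2e^{-cn}$.

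Suppose $v\notin S$. At most $\beta n/4$ coordinates of $v$ exceed $r$ in absolute value. So for every $s\in[s_0,e^{cn/2}]$, at least $\beta n/2$ indices $j\in J$ have $|v_j|\le r$ and $|\sin(sb_jv_j)|>\delta$. For $0\le s\le s_0$, the indices obtained from $s_0$ satisfy $|\sin(sb_jv_j)|\ge\delta s/s_0$, by concavity of sine on $[0,1]$. Take $s=|t|\,|B^{-1}u|/\sqrt n$ and decrease $c$.
\end{proof}

\section{Fourier decay for quadratic forms}\label{sec:quadratic}

Let $e^{-c_*n}\le\tau\le1$, where $c_*=c_*(K)$ is sufficiently small. Let $B\in\mc A_n(K)$ be almost surely invertible, put $Q=B^{-1}$, and assume that $\P[\|Q\|>\tau^{-3}]\le n\tau^2$. Let $X\in\R^n$ be independent of $B$, with independent $K$-nondegenerate coordinates and $\E|X|^2\le Kn^2$. Define
\[f(X)=\ip{QX,X},\quad w(X)=\big(1-e^{-|QX|^2/n}\big)^{28},\quad M=\frac{\|Q\|_{\HS}}{\sqrt n},\quad\nu^2=\frac1n\sum_{k\ge5}s_k(Q)^2.\]
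The weight $w$ suppresses the region where the gradient of $f$ is small.

\begin{proposition}\label{prop:fourier}
There is a function $\mc R=\mc R(B)\ge0$ with $\E\mc R\lesssim n^2\tau^2$ such that
\begin{align}
\int_{|t|\le1/\tau}\big|\E[we^{itf}\mid B]\big|\,dt&\lesssim(1+M)^{1/2}/\sqrt n+\mc R/\tau,\label{eq:weighted}\\
\big|\E[e^{itf}\mid B]\big|&\lesssim(1+nt^2\nu^2)^{-1}+\mc R\qquad(|t|\le1/\tau).\label{eq:unweighted}
\end{align}
\end{proposition}

We first reduce to random signs. Let $X'$ be an independent copy of $X$, and let $J=\{j:1/K\le|X_j-X_j'|\le K\}$. Put $a_j=(X_j+X_j')/2$ and $b_j=|X_j-X_j'|/2$ for $j\in J$, and put $a_j=X_j$ and $b_j=0$ otherwise. Given $(a,b)$, we may write $X_j=a_j+b_j\sigma_j$ with independent uniform signs $\sigma_j$.

Split $J$ into nearly equal parts $J_1,J_2,J_3$. Let $Y_j=b_j(\sigma_j-\sigma_j')\one[j\notin J_1]$, where $\sigma'$ is an independent copy of $\sigma$, and let $g$ be an independent standard Gaussian vector. Call $(B,a,b)$ \emph{typical} if
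\begin{itemize}
\item $\mc E_1$ holds, $\|Q\|\le\tau^{-3}$, $|a|\le1/\tau$, and $|J|\ge n/(2K)$;
\item for each $u\in\{X,Y,g\}$ and $\ell\in\{1,2,3\}$, with conditional probability at least $1-\tau^4$, the inequality in \eqref{eq:arith} holds for $u$ and $J_\ell$ at all $|t|\le2/\tau$.
\end{itemize}
Here $\alpha$ comes from Corollary~\ref{cor:arith} with $\beta=1/(7K)$.

Given $(a,b)$, each $u$ is independent of $B$. Under the first condition, $2|Qu|/\tau\le e^{cn}$ unless $u=g$ and $|g|>n$. Corollary~\ref{cor:arith} and Markov's inequality therefore show that $(B,a,b)$ is typical except with probability $O(n^2\tau^2)$. We set $\mc R=\tau^2+\P[\text{not typical}\mid B]$, and from now on we fix a typical triple. Write $\Phi(t)=\E_\sigma[we^{itf}]$ and $s=|t|\sqrt n$.

\subsection{Gaussian domination}
\begin{lemma}\label{lem:gauss}
Let $D(t)=\det(\mathrm{Id}+8\alpha^2t^2Q^2)^{-1/4}$. For $|t|\le1/\tau$,
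\[|\Phi(t)|+\sup_\zeta\big|\E_\sigma e^{itf+i\ip{\zeta,X}}\big|\lesssim D(t)+\tau^2,\]
and
\begin{equation}\label{eq:D}
D(t)\lesssim\min\big\{(1+s^2M^2)^{-1/4},\ (1+s^2\nu^2)^{-1},\ e^{-c\min(t^2,n)}\big\}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Cauchy--Schwarz in the signs indexed by $J_1$, duplicating the other signs. Typicality for $(Y,J_1)$ then gives
\[\big|\E_\sigma e^{itf+i\ip{\zeta,X}}\big|^2\le\E_Y\prod_{j\in J_1}|\cos(2tb_j(QY)_j)|\le\E_Ye^{-2\alpha t^2|QY|^2}+O(\tau^4).\]
Write the exponential as $\E_ge^{2i\sqrt\alpha\,t\ip{Qg,Y}}$ and average over $Y$. Typicality for $(g,J_2)$ gives
\[\E_Ye^{-2\alpha t^2|QY|^2}\le\E_g\prod_{j\in J_2}\cos^2\big(2\sqrt\alpha\,tb_j(Qg)_j\big)\le\E_ge^{-4\alpha^2t^2|Qg|^2}+O(\tau^4)=D(t)^2+O(\tau^4).\]
The bound for $\Phi$ follows, because $w$ is a linear combination of the functions $e^{-l|QX|^2/n}$, $0\le l\le28$, and each of these is an average of characters $e^{i\ip{\zeta,X}}$.

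The first bound in \eqref{eq:D} follows from $\prod(1+x_k)\ge1+\sum x_k$. For the second, apply this inequality separately to each residue class of $k$ modulo $4$; in each class $\sum s_k(Q)^2\ge n\nu^2/4$. The third follows from the last assertion of Lemma~\ref{lem:vol}.
\end{proof}

\subsection{Non-stationary phase}
When $Q$ is close to having rank one, $D(t)$ decays too slowly. The next lemma uses the weight to recover integrable decay.

\begin{lemma}\label{lem:phase}
For $1\le s\le\sqrt n\log n$ we have $|\Phi(t)|\lesssim(1+M)^2s^{-7/4}+\tau^2$.
\end{lemma}
\begin{proof}
We may assume that $s$ exceeds a large constant and that $M\le s^{7/8}$. By Lemma~\ref{lem:gauss} we may also assume that $\nu\le s^{-1/8}$.

Let $y_j$ be independent Bernoulli variables with mean $q=s^{-15/8}\le1/2$, and put $Z_j=-2b_j\sigma_jy_j$. Then $X+Z$ has the same law as $X$, and
\[f(X+Z)=f(X)+\sum_jy_j\Delta_j+G,\quad\Delta_j=-4b_j\sigma_j(QX)_j+4b_j^2Q_{jj},\quad G=\sum_{j\ne k}Q_{jk}Z_jZ_k.\]
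With $\Theta(y)=w(X+Z)e^{itG}$, this gives
\begin{equation}\label{eq:flip}
|\Phi(t)|\le\E_\sigma\Big|\E_y\big[\Theta(y)e^{it\sum_jy_j\Delta_j}\big]\Big|.
\end{equation}
Put $\mathrm{Err}(y)=|QZ|^2/n+t^2G^2$. Orthogonality of the signs gives
\begin{equation}\label{eq:err}
\E_{\sigma,y}\mathrm{Err}(y)\lesssim qM^2+s^2q^2M^2\lesssim M^2s^{-7/4}.
\end{equation}
The same bound holds if some coordinates of $y$ are set to zero.

If $|QX|^2<ns^{-1/16}$, then $|\Theta(y)|\lesssim s^{-7/4}+|QZ|^2/n$. By \eqref{eq:err}, such $\sigma$ make an acceptable contribution to \eqref{eq:flip}. So do the $\sigma$ for which \eqref{eq:arith} fails for $X$ and some $J_\ell$. Fix any other $\sigma$.

Write $Q=Q'+Q''$, where $Q'$ is the spectral part belonging to the four largest singular values. Then
\[\sum_j\min(1,t^2Q_{jj}^2)\le2|t|\sum_j|Q'_{jj}|+2t^2\|Q''\|_{\HS}^2\le4sM+2s^2\nu^2\le6s^{15/8}.\]
Since $\min(t^2|QX|^2,n)\ge s^{31/16}$, we deduce from \eqref{eq:arith} that for each $\ell$,
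\[\sum_{j\in J_\ell}\sin^2(t\Delta_j/2)\ge\frac\alpha2s^{31/16}-Cs^{15/8}\ge cs^{31/16}.\]
As $|\E e^{ity_j\Delta_j}|\le\exp(-q\sin^2(t\Delta_j/2))$, it follows that
\begin{equation}\label{eq:cancel}
\Big|\E_ye^{it\sum_{j\in J_\ell}y_j\Delta_j}\Big|\le\exp(-cs^{1/16}).
\end{equation}

For $S\subseteq\{1,2,3\}$, let $y^S$ be the restriction of $y$ to $\bigcup_{\ell\in S}J_\ell$, extended by zero. The function $z\mapsto(1-e^{-|z|^2})^{28}$ has gradient and Hessian bounded by an absolute constant. By Taylor's theorem, $\Theta(y)$ therefore differs by $O(\mathrm{Err}(y))$ from a polynomial of degree at most $2$ in $y$. A third mixed difference annihilates this polynomial, so
\[\Big|\sum_S(-1)^{|S|}\Theta(y^S)\Big|\lesssim\sum_S\mathrm{Err}(y^S).\]
Up to an error controlled by \eqref{eq:err}, we may thus replace $\Theta(y)$ in \eqref{eq:flip} by a signed sum of the seven terms $\Theta(y^S)$ with $S\ne\{1,2,3\}$. Each of these is bounded by $1$ and does not depend on the variables in some $J_\ell$. By \eqref{eq:cancel}, each contributes at most $\exp(-cs^{1/16})$.
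\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fourier}]
Lemma~\ref{lem:gauss} gives \eqref{eq:unweighted}. For \eqref{eq:weighted}, the range $\log n\le|t|\le1/\tau$ contributes $O(n^{-1/2}+\tau)$, by the last bound in \eqref{eq:D}. The range $|t|\le\log n$ contributes at most a constant times
\[\tau+\frac1{\sqrt n}\int_0^\infty\min\big\{(1+s^2M^2)^{-1/4},(1+M)^2s^{-7/4}\big\}\,ds.\]
Splitting at $s=\max(1,M^2)$ shows that this integral is $O((1+M)^{1/2})$. Finally, average over $(a,b)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Spectral averaging}
Let $\kappa$ be the probability density proportional to $(\sin(x/4)/x)^4$. It has finite variance, its characteristic function $\widehat\kappa$ is supported in $[-1,1]$, and so $\kappa\le1/\pi$. Let $U_1,\dots,U_n$ be independent of each other and of $A$, with density $\kappa$. Put
\[\widetilde A=A+\tau\operatorname{diag}(U_1,\dots,U_n),\qquad\kappa_\tau(x)=\kappa(x/\tau)/\tau,\qquad\tau=e^{-c_3n},\]
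where $c_3=c_3(K)$ is sufficiently small. Then
\begin{equation}\label{eq:close}
\P[\|\widetilde A-A\|>\sqrt\tau]\lesssim n\tau.
\end{equation}
If $B$ is a principal submatrix of $\widetilde A$ of size $n'\ge n/2$ and $|E|\le\sqrt n$, then $B-E\in\mc A_{n'}(K')$ with $K'=O(K)$. We use the preceding sections with this $K'$, and we ignore the bounded ratio between $n$ and $n'$.

Let $B_i$ be $\widetilde A$ with row and column $i$ removed, and let $X_i$ be column $i$ without its diagonal entry. Put
\[Q_i(E)=(B_i-E)^{-1},\qquad f_i(E)=\ip{Q_i(E)X_i,X_i}+E-A_{ii},\]
and let $w_i(E)$ and $M_i(E)$ be the associated quantities from Section~\ref{sec:quadratic}. Let $(\lambda_k,v_k)$ be orthonormal eigenpairs of $\widetilde A$, and let $\mc N(\Gamma)$ count the eigenvalues in $\Gamma$.

\begin{lemma}[Spectral averaging, cf.\ \cite{Weg}]\label{lem:avg}
Almost surely, $v_k(i)\ne0$ implies that $v_k$ is proportional to $(1,-Q_i(\lambda_k)X_i)$, where the $1$ is in position $i$. For every measurable $g(E)=g(E,B_i,X_i)\ge0$,
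\[\E\sum_kv_k(i)^2g(\lambda_k)=\int\E\big[g(E)\kappa_\tau(f_i(E))\big]\,dE.\]
\end{lemma}
\begin{proof}
Fix everything except $y=\tau U_i$. If $v$ and $v'$ are eigenvectors with the same eigenvalue for two values $y$ and $y'$, then $(y-y')v(i)v'(i)=0$. Thus, for all but finitely many $y$, eigenvectors whose eigenvalue lies in the spectrum of $B_i$ vanish at $i$. Any other $E$ is an eigenvalue exactly when $y=f_i(E)$. It is then simple, with the stated eigenvector, and
\[v(i)^{-2}=1+|Q_i(E)X_i|^2=f_i'(E).\]
Change variables on each interval between the eigenvalues of $B_i$.
\end{proof}

Summing over $i$ shows that $\E\mc N(\cdot)$ has density
\begin{equation}\label{eq:rho}
\rho(E)=\sum_i\E\kappa_\tau(f_i(E))\le n/(\pi\tau).
\end{equation}
The same bound holds for principal submatrices. Hence $B_i-E$ is almost surely invertible, $\P[\|Q_i(E)\|>\tau^{-3}]\le(n-1)\tau^2$, and Proposition~\ref{prop:fourier} applies.

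\begin{lemma}\label{lem:key}
Let $\Gamma\subseteq[-\sqrt n,\sqrt n]$ be an interval. Let $\mc G$ be an event, and let $\mc G_i\supseteq\mc G$ be events determined by $B_i$. Then
\[\E[\mc N(\Gamma);\mc G]\lesssim\int_\Gamma\Big(\frac1{\sqrt n}\sum_i\E\big[(1+M_i(E))^{1/2};\mc G_i\big]+n^3\tau\Big)dE.\]
The same holds with $\widetilde A$ replaced by any principal submatrix of size at least $2n/3$.
\end{lemma}
\begin{proof}
If $v_k$ is incompressible, then by \eqref{eq:spread} there are at least $cn$ indices $i$ with $c/n\le v_k(i)^2\le C/n$. For these indices $|Q_i(\lambda_k)X_i|^2\ge cn$, so $w_i(\lambda_k)\ge c$. Thus every $k$ satisfies
\[\one_{\mc G}\lesssim\sum_iv_k(i)^2\big(w_i(\lambda_k)\one_{\mc G_i}+\one[v_k\text{ is compressible}]\big).\]
Sum over $\lambda_k\in\Gamma$ and apply Lemma~\ref{lem:avg}. For the first term, Fourier inversion and \eqref{eq:weighted} give
\[\E[w_i\kappa_\tau(f_i)\mid B_i]\lesssim(1+M_i)^{1/2}/\sqrt n+\mc R/\tau.\]
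For the second, $x=(1,-Q_i(E)X_i)$ satisfies $(\widetilde A-E)x\in\R e_i$. By Lemma~\ref{lem:comp}, it is compressible with probability at most $e^{-cn}\le\tau^2$, and $\kappa_\tau\le1/\tau$.
\end{proof}

\subsection{Bootstrapping}
\begin{proposition}\label{prop:wegner}
For every interval $\Gamma\subseteq[-4,4]$ we have $\E\mc N(\Gamma)\lesssim\sqrt n\,|\Gamma|$. Moreover,
\begin{equation}\label{eq:Mtail}
\P[M_i(E)\ge y]\lesssim1/y\quad\text{for all }i,\ |E|\le4,\text{ and }y>0.
\end{equation}
\end{proposition}
\begin{proof}
For $0\le k\le\log_2n+3$, let $W_k$ be the least number with the following property: every principal submatrix of $\widetilde A$ of size $n-k$ has, in expectation, at most $W_k\sqrt n|\Gamma|$ eigenvalues in each interval $\Gamma\subseteq[-4-k,4+k]$. By \eqref{eq:rho}, $W_k\le e^n$.

Let $B$ be a principal submatrix of size $n-k-1$, let $|E|\le4+k$, and let $y\ge2$. Consider $\|(B-E)^{-1}\|_{\HS}^2=\sum_\lambda(\lambda-E)^{-2}$. The probability that some eigenvalue lies within $1/(y\sqrt n)$ of $E$ is at most $2W_{k+1}/y$. The eigenvalues at distance between $1/(y\sqrt n)$ and $1$ contribute at most $2W_{k+1}yn$ in expectation. The others contribute at most $n$. By Markov's inequality,
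\begin{equation}\label{eq:boot}
\P\big[\|(B-E)^{-1}\|_{\HS}\ge y\sqrt n\big]\le6W_{k+1}/y.
\end{equation}
Integrating this tail in Lemma~\ref{lem:key} gives $W_k\le C(1+W_{k+1}^{1/2})$. After $\log_2n$ iterations we obtain $W_0,W_1=O(1)$. Now \eqref{eq:Mtail} follows from \eqref{eq:boot}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon\le1$. Put $\eta=\epsilon/\sqrt n+\sqrt\tau$. By \eqref{eq:close} and Proposition~\ref{prop:wegner},
\begin{equation}\label{eq:upper}
\P[s_n(A)\le\epsilon/\sqrt n]\le\E\mc N([-\eta,\eta])+O(n\tau)\lesssim\epsilon+\sqrt{n\tau}.\qedhere
\end{equation}
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

Now let $A=A_n$ be as in Theorem~\ref{thm:sharp}, so that $A\in\mc A_n(K)$ for some $K$ depending on $\xi$. We keep the notation of Section~\ref{sec:main}. The following input is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:univ}
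For $\varphi\in C_c^\infty(\R)$, let $S_\varphi=\sum_k\varphi(\sqrt n\lambda_k(A))$. Then $\E S_\varphi\to\frac1\pi\int\varphi$ and $\limsup\operatorname{Var}S_\varphi\le C\int\varphi^2$, where $C$ is absolute.
\end{proposition}

By \eqref{eq:close} and Weyl's inequality, the same holds for $\widetilde A$. So $\varrho_n(x)=\rho(x/\sqrt n)/\sqrt n$ converges weakly to $1/\pi$. We upgrade this to uniform convergence.

\begin{proposition}\label{prop:flat}
We have $\|\varrho_n-1/\pi\|_{L^\infty[-3,3]}\to0$.
\end{proposition}
\begin{proof}
Let $R$ be large, and let $\chi_i$ indicate that $B_i$ has at least $5$ eigenvalues in $\Gamma_R=[-R/\sqrt n,R/\sqrt n]$. Write $\varrho_n=\varrho_n'+\varrho_n''$ by inserting $\chi_i$ and $1-\chi_i$, respectively, in \eqref{eq:rho}.

Let $\mc G$ be the event that some $\chi_i$ vanishes, and let $\mc G_j$ be the event that $B_j$ has at most $6$ eigenvalues in $\Gamma_R$. By interlacing, $\mc G\subseteq\mc G_j\subseteq\{\mc N(\Gamma_R)\le7\}$. Proposition~\ref{prop:univ} and Chebyshev's inequality give $\P[\mc G_j]\lesssim1/R+o(1)$. By Lemma~\ref{lem:avg}, the integral of $\varrho_n''$ over $\sqrt n\,\Gamma$ is at most $\E[\mc N(\Gamma);\mc G]$. Lemma~\ref{lem:key}, H\"older's inequality, and \eqref{eq:Mtail} therefore yield
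\[\varrho_n''\lesssim R^{-1/3}+o(1)\quad\text{almost everywhere on }[-4,4].\]

If $\chi_1=1$ and $|x|\le4$, then the matrix $Q_1(x/\sqrt n)$ has $\nu\ge1/(R+4)$. By symmetry in $i$, Fourier inversion, and \eqref{eq:unweighted}, for every fixed $T$,
\[\varrho_n'(x)=g_n(x)+O(R^2/T)+o(1),\qquad g_n(x)=\frac1{2\pi}\int_{-T}^T\widehat\kappa\Big(\frac{\tau s}{\sqrt n}\Big)\E\big[\chi_1e^{isf_1(x/\sqrt n)/\sqrt n}\big]\,ds.\]
The functions $g_n$ are equicontinuous on $[-4,4]$. Indeed, with $E=x/\sqrt n$ and $E'=x'/\sqrt n$, the resolvent identity gives
\[\frac{|f_1(E)-f_1(E')|}{\sqrt n}\le|x-x'|\,\frac{1+|Q_1(E)X_1|\,|Q_1(E')X_1|}n.\]
The last fraction is bounded in probability, uniformly in $n,x,x'$, by \eqref{eq:Mtail} and the identity $\E[|Q_1X_1|^2\mid B_1]=\|Q_1\|_{\HS}^2$.

Given $\delta>0$, choose $R$ and then $T$ so that $|\varrho_n-g_n|\le\delta$ almost everywhere on $[-4,4]$ for large $n$. Testing against finitely many narrow bump functions shows that $|g_n-1/\pi|\le2\delta$ on $[-3,3]$ for large $n$.
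\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We may assume $\epsilon\le2$. The upper bound follows from the first inequality in \eqref{eq:upper} and Proposition~\ref{prop:flat}.

For the lower bound we may assume that $\eta=\epsilon/\sqrt n-\sqrt\tau$ is positive. Put $\Gamma=[-\eta,\eta]$. By \eqref{eq:close},
\[\P[s_n(A)\le\epsilon/\sqrt n]\ge\E\mc N(\Gamma)-\E[\mc N(\Gamma);\mc N(\Gamma)\ge2]-O(n\tau).\]
The first term is $(2/\pi+o(1))\eta\sqrt n$. If $\mc N(\Gamma)\ge2$, then each $B_i$ has an eigenvalue in $\Gamma$. Call this latter event $\mc G_i$. On it, $M_i(E)\ge1/(2\epsilon)$ for all $E\in\Gamma$. By Lemma~\ref{lem:key} and \eqref{eq:Mtail}, the second term is $O(\epsilon^{3/2}+n^3\tau)$.
\end{proof}

\appendix
\section{Local statistics with finite variance}\label{app}

We prove Proposition~\ref{prop:univ} by the three-step strategy of Erd\H os, Schlein, Yau, and Yin, which is also used in \cite{Agg}. Two changes remove the need for higher moments. We bound resolvent entries using Lemma~\ref{lem:sb}, and we add the Gaussian component using a bounded drift.

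Put $t=n^{-4/5}$, $\delta=10^{-3}$, and $\psi(\xi)=(\operatorname{sgn}\xi-\E\operatorname{sgn}\xi)/\E|\xi|$. Then $\psi$ is bounded, $\E\psi(\xi)=0$, and $\E\xi\psi(\xi)=1$. Below, $H$ is any symmetric matrix such that the $\sqrt nH_{ij}$, $i\le j$, are independent and each has the law of
\[\xi-t'\psi(\xi)+\sqrt{2t''}\,g\quad\text{for some }t',t''\in[0,2t],\]
where $g$ is an independent standard Gaussian. These variables are centered, have variance $1+o(1)$, have uniformly integrable squares, and are $K$-nondegenerate for a fixed $K$. All estimates are uniform over such $H$. An event is \emph{overwhelming} if it fails with probability $O_D(n^{-D})$ for every $D$.

For $z=E+i\eta$ with $\eta>0$, put $G=(H-z)^{-1}$ and $m=\frac1n\Tr G$. Let $G^{(I)}$ be the resolvent of $H$ with the rows and columns in $I$ removed, padded with zeros, and let $m^{(I)}=\frac1n\Tr G^{(I)}$. Let $x_I$ consist of the columns of $H$ indexed by $I$, with the rows in $I$ set to zero. We use the identities
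\begin{gather}
\sum_j|G_{jj}-G^{(i)}_{jj}|=\sum_j\frac{|G_{ij}|^2}{|G_{ii}|}=\frac{\Im G_{ii}}{\eta|G_{ii}|}\le\frac1\eta,\label{eq:ward}\\
(G_{I\times I})^{-1}=H_{I\times I}-z-x_I^TG^{(I)}x_I.\label{eq:schur}
\end{gather}
Let $\Lambda_I(z)$ be the least eigenvalue of $x_I^T(\Im G^{(I)})x_I$. By \eqref{eq:schur}, $\|G_{I\times I}\|\le1/\Lambda_I(z)$, whatever the value of $H_{I\times I}$.

\subsection{A local law}
Let $\mc D=\{z:|E|\le1,\ n^{-1+\delta}\le\eta\le10\}$, and let $m_{\rm sc}$ be the root of $m^2+zm+1$ in the upper half plane.

\begin{lemma}\label{lem:entry}
Fix $b>0$. For $z\in\mc D$ and $|I|\in\{1,2\}$, the event that $\Im m^{(I)}\ge b$ implies $\Lambda_I(z)\ge cb$ is overwhelming. Consequently, so is the event that $\Im m\ge b$ implies $\max_j|G_{jj}|\le C/b$. The same is true with $G^{(i)},m^{(i)}$ in place of $G,m$.
\end{lemma}
\begin{proof}
Condition on the minor, and put $R=(\eta\Im G^{(I)})^{1/2}$. Then $\|R\|\le1$ and $\|R\|_{\HS}^2\ge n\eta b\ge bn^\delta$. Let $X$ be a column of $\sqrt n\,x_I$. If there is a second column $X'$, condition on it and let $P$ project onto $(RX')^\perp$; otherwise let $P=\mathrm{Id}$. Since $\|PR\|_{\HS}^2\ge n\eta b-1$, Lemma~\ref{lem:sb} shows that $|PRX|^2\ge cn\eta b$ is overwhelming. The least eigenvalue of the Gram matrix of two vectors is at least half the smaller of the squared distances from each to the span of the other. This proves the first claim. The others follow from \eqref{eq:ward} and \eqref{eq:schur}, applied to $H$ or to its minor.
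\end{proof}

\begin{lemma}\label{lem:local}
For every fixed $a>0$, the event $\sup_{\mc D}|m-m_{\rm sc}|\le a$ is overwhelming.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:vol}, we can fix $b>0$ such that $\Im m_{\rm sc}\ge2b$ on $\mc D$, and such that it is overwhelming that $\Im m(E+10i)\ge2b$ for all $|E|\le1$. Fix $z\in\mc D$ and put
\[\Psi=\frac1n\sum_j\min\big(1,|G_{jj}+(z+m)^{-1}|\big).\]
For a large constant $C_1$, define
\[\mc B_k=\{\Psi\ge a-C_1kn^{-\delta},\ \Im m\ge b-C_1kn^{-\delta}\}.\]
Define $\mc B_k^{(i)}$ in the same way from $G^{(i)}$ and $m^{(i)}$. As long as $C_1(k+2)n^{-\delta}\le\min(a,b)/2$, \eqref{eq:ward} gives $\mc B_k\subseteq\mc B_{k+1}^{(i)}\subseteq\mc B_{k+2}$.

Condition on a minor with $\Im m^{(i)}\ge b/2$ and $\max_j|G_{jj}^{(i)}|\le2C/b$. Then $x_i^TG^{(i)}x_i-m^{(i)}\to0$ in $L^1$, uniformly in the minor. For the diagonal part, this is the weak law of large numbers for uniformly integrable variables with bounded coefficients. The off-diagonal part has second moment $O(\|G^{(i)}\|_{\HS}^2/n^2)=O(n^{-\delta})$. By \eqref{eq:schur} and \eqref{eq:ward}, the $i$th summand of $\Psi$ has conditional expectation $o(1)$. Lemma~\ref{lem:entry} now gives
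\[\frac a2\P[\mc B_k]\le\E[\Psi;\mc B_k]\le o(1)\,\P[\mc B_{k+2}]+O_D(n^{-D}).\]
Iterating this a number of times proportional to $n^\delta$ shows that the complement of $\mc B_0$ is overwhelming.

Together with Lemma~\ref{lem:entry}, this makes it overwhelming that $\Im m\ge b$ implies $|m^2+zm+1|\lesssim a$. The second root of this quadratic lies in the lower half plane, so in that case $|m-m_{\rm sc}|\lesssim a$. For small $a$ this gives $\Im m\ge3b/2$. Take a union bound over an $n^{-3}$-net of $\mc D$, and decrease $\eta$ from $10$ in steps, using that $m$ is $n^2$-Lipschitz on $\mc D$. Finally, rescale $a$.
\end{proof}

\subsection{Adding a Gaussian component}
Let $W$ be a GOE matrix with off-diagonal variance $1/n$ and diagonal variance $2/n$. We use the following case of \cite[Theorem~2.2]{LSY}.

\begin{theorem}[Landon, Sosoe, and Yau]\label{thm:LSY}
Let $V=V_n$ be deterministic symmetric matrices with $\|V\|\le n^{O(1)}$ and Stieltjes transform $m_V$. Suppose that $c\le\Im m_V(E+i\eta)\le C$ for $|E|\le n^{-1/10}$ and $n^{-1+\delta}\le\eta\le10$. Let $T=2n^{-4/5}$, and let $\rho_T$ be the density of the free convolution of the spectral measure of $V$ with the semicircle law of variance $T$. Then the correlation measures of the points $n\rho_T(0)\lambda_k(V+\sqrt TW)$ converge vaguely to those of the GOE bulk process of intensity $1$.
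\end{theorem}

Put $t_{ij}=t$ for $i\ne j$ and $t_{ii}=2t$. Let $\sqrt n\,V_{ij}=A_{ij}-t_{ij}\psi(A_{ij})$, and let $H'=V+\sqrt{2t}\,W$. By Lemma~\ref{lem:local} and Markov's inequality, outside an event of probability $O(n^{-3})$ we have $\|V\|\le n^3$ and $\sup_{\mc D}|m_V-m_{\rm sc}|=o(1)$. So Theorem~\ref{thm:LSY} applies conditionally on $V$. The convergence is uniform, since it holds along every sequence of such $V$.

The Stieltjes transform of $\rho_T$ at $z$ equals $m_V(\omega)$, where $\omega$ is the unique solution of $\omega-Tm_V(\omega)=z$ in the upper half plane \cite{Bia}. For $|z|\le T/10$, Rouch\'e's theorem places this solution in the disc $|\omega-iT|\le T/2$, on which $m_V=i+o(1)$. Thus $\rho_T(0)=1/\pi+o(1)$.

Write $S_\varphi(H)=\sum_k\varphi(n\lambda_k(H))$. The two-point cluster function of the GOE bulk process is integrable \cite{Meh}. Hence $S_\varphi(H')$ satisfies both conclusions of Proposition~\ref{prop:univ}.

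\subsection{Removing the Gaussian component}
\begin{proof}[Proof of Proposition~\ref{prop:univ}]
It remains to show that the first two moments of $S_\varphi(A/\sqrt n)$ and $S_\varphi(H')$ differ by $o(1)$. Constants may now depend on $\varphi$. Put $\theta=n^{-1/100}$ and $\eta_0=n^{-1+\delta}$. For $|E|,\eta\le\eta_0$ and real $\lambda$,
\begin{equation}\label{eq:mono}
\frac\eta{3\eta_0}\Im\frac1{\lambda-i\eta_0}\le\Im\frac1{\lambda-z}\le\frac{3\eta_0}\eta\Im\frac1{\lambda-i\eta_0}.
\end{equation}
Define
\[S^\theta(H)=\frac1\pi\int\varphi(x)\Im m\big((x+i\theta)/n\big)\,dx.\]
Convolution with the Poisson kernel of width $\theta$ changes $\varphi(x)$ by $O(\theta/(1+x^2))$. By \eqref{eq:mono} and Lemma~\ref{lem:local}, the bounds $|S_\varphi|\lesssim n^\delta$ and $|S_\varphi-S^\theta|\lesssim\theta n^\delta$ are therefore overwhelming. Both statistics are always $O(n)$. So it suffices to compare the expectations of $F=S^\theta$ and of $F=(S^\theta)^2$.

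Replace the entries of $A/\sqrt n$ by those of $H'$, one symmetric pair at a time. Consider position $(i,j)$, put $I=\{i,j\}$, and regard $F$ as a function of $y=\sqrt nH_{ij}$. The event
\[1/2\le\Im m^{(I)}(i\eta_0)\le2,\qquad\Lambda_I(i\eta_0)\ge c\]
does not depend on $y$, and it is overwhelming by Lemmas~\ref{lem:entry} and~\ref{lem:local}. On this event, \eqref{eq:ward} and \eqref{eq:mono} give
\[\|G_{I\times I}\|+\Im m\lesssim n^\delta/\theta\]
at all points $z=(x+i\theta)/n$ with $x\in\operatorname{supp}\varphi$, and for \emph{all} real $y$. Since $\|(G^2)_{I\times I}\|\le\|G_{I\times I}\|/\eta$, differentiating the resolvent gives $|\partial_y^km|\lesssim n^{-k/2}\|G_{I\times I}\|^k/\theta$. It follows that
\[\|F^{(k)}\|_\infty\lesssim n^{-k/2+1/10}\qquad(k=1,2,3).\]

With $r=t_{ij}$, Taylor expansion around $\xi$ gives
\[\E F\big(\xi-r\psi(\xi)+\sqrt{2r}\,g\big)-\E F(\xi)=r\,\E[F''(\xi)-\psi(\xi)F'(\xi)]+O\big(t^2\|F''\|_\infty+t^{3/2}\|F'''\|_\infty\big).\]
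Expanding around $0$ shows that $\E F''(\xi)$ and $\E\psi(\xi)F'(\xi)$ both equal $F''(0)+O(\|F'''\|_\infty)$. For the latter we use $\E\psi(\xi)=0$, $\E\xi\psi(\xi)=1$, and $\E|\psi(\xi)|\xi^2<\infty$. Summing over all positions, the total change is
\[O\big(n^2(tn^{-7/5}+t^2n^{-9/10})\big)+o(1)=o(1).\qedhere\]
\end{proof}

\end{document}
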